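\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ui}{u^{\rm inc}}
\newcommand{\us}{u^{\rm sc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
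\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the regularity of non-scattering elastic inhomogeneities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An elastic inclusion that fails to scatter one incident wave gives rise to a Bernoulli type free boundary problem for a strongly coupled system. We prove, without any maximum principle, that flat non-degenerate free boundaries of such systems are $C^{1,\alpha}$. By classifying blow-ups we deduce that a non-scattering Lipschitz inclusion has $C^{1,\alpha}$ boundary, analytic if the coefficients are, wherever the incident wave is non-degenerate. This holds for every elasticity tensor in the plane, for every isotropic tensor in three dimensions, and for almost every tensor in any dimension. For the remaining tensors the singular set has dimension less than $n-1$. We also treat inclusions that are only measurable.
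\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Small displacements $U$ of an elastic solid with density $\tilde\rho$ and stiffness $\tilde\cC$ obey the system
\[
\tilde\rho(x)\,\p_t^2U-\nabla\cdot(\tilde\cC(x)\nabla U)=0\quad\text{in }\R^n\times\R,\qquad n\ge2 .
\]
Here $(\nabla U)_{ij}=\p_jU_i$ and the divergence acts on rows. We ask which shapes an inclusion can have if a single time-harmonic wave passes it undisturbed.

An \emph{elasticity tensor} is a real tensor with $C_{ijk\ell}=C_{k\ell ij}=C_{jik\ell}$ such that $\cC M:M>0$ for all symmetric matrices $M\ne0$. It is \emph{isotropic} if $\cC M=\lambda(\tr M)\Id+\mu(M+M^T)$. The background has a constant elasticity tensor $\cC_0$ and density $1$. The inclusion occupies a bounded measurable set $\Omega$, so that
\[
\tilde\cC=\cC\chi_\Omega+\cC_0\chi_{\R^n\setminus\Omega},\qquad \tilde\rho=\rho\chi_\Omega+\chi_{\R^n\setminus\Omega}.
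\]
Throughout, $\cC$ is a field of elasticity tensors of class $C^\alpha$ near $\overline\Omega$, with $0<\alpha<1$, and $\rho$ is real and bounded. An incident wave of frequency $\kappa>0$ is a nonzero solution of $\nabla\cdot(\cC_0\nabla\ui)+\kappa^2\ui=0$ in $\R^n$.

\begin{definition*}
The medium $(\Omega,\cC,\rho)$ is \emph{non-scattering} for $\ui$ if there is $\us\in H^1_{\rm loc}(\R^n)$, vanishing a.e.\ outside $\Omega$, such that $u^{\rm to}=\ui+\us$ solves $\nabla\cdot(\tilde\cC\nabla u^{\rm to})+\kappa^2\tilde\rho u^{\rm to}=0$ in $\R^n$.
\end{definition*}

For an isotropic background and a Lipschitz inclusion with connected exterior, Rellich's lemma shows that this amounts to the vanishing of the far-field pattern. The coefficients are real, so we take all fields to be real. For a complex wave, our results apply to $\operatorname{Re}(e^{i\theta}\ui)$ with any $\theta$.

Since $\nabla\us=0$ a.e.\ outside $\Omega$, the definition says that
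\begin{equation}\label{eq:elastic}
\nabla\cdot(\cC\nabla\us-F\chi_\Omega)=h\chi_\Omega,\qquad \us=0\text{ a.e.\ outside }\Omega,
\end{equation}
where
\begin{equation}\label{eq:F}
F=(\cC_0-\cC)\nabla\ui,\qquad h=-\kappa^2\big(\rho\us+(\rho-1)\ui\big).
\end{equation}
The matrix $F$ is symmetric. On a Lipschitz boundary with inward normal $\nu$, \eqref{eq:elastic} prescribes both the displacement $\us=0$ and the traction $(\cC\nabla\us)\nu=F\nu$. This is a free boundary problem of Bernoulli type.

For scalar waves, the study of scattering by singular boundaries began with \cite{BPS14}. Free boundary methods were brought in by \cite{CV23,SS21} for a contrast in the refractive index, and by \cite{CVX23} for a contrast in the leading coefficient; see the survey \cite{CV26}. Building on \cite{ACS01}, Kow, Salo and Shahgholian \cite{KSS24} proved that a non-scattering Lipschitz boundary is $C^{1,\alpha}$ where the scalar counterpart of $F\nu$ has a strict sign. Degenerate cases are studied in \cite{KSS25}. The proof in \cite{KSS24} shows that the scattered field has a sign and then uses the theory of viscosity solutions. Neither step is available for systems, and the elastic case was left open in \cite[Section 1.3]{KSS24}.

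The known elastic results concern special singularities. Corners in isotropic media with constant stiffness are treated in \cite{BL19,DLS21}. The recent paper \cite{KSS26} treats piecewise $C^1$ planar domains and edges with variable anisotropic stiffness, and records that the elastic analogue of the theorem of \cite{KSS24} is still unknown. We prove such an analogue here.

\subsection{Main results}
We identify sets that differ by a null set. Thus $\p\Omega$ consists of the points all of whose neighborhoods meet both $\Omega$ and its complement in positive measure. A point $x_0\in\p\Omega$ is \emph{regular} if near $x_0$, in suitable coordinates, $\Omega$ is the epigraph of a $C^{1,\alpha}$ function. A \emph{blow-up} of $\Omega$ at $x_0$ is an $L^1_{\rm loc}$ limit of $(\Omega-x_0)/r_j$ with $r_j\to0$.

We call a set of elasticity tensors \emph{thin} if it is the zero set of a real-analytic function that does not vanish identically on the isotropic tensors. A thin set is closed and has measure zero. The same is true within any linear class containing the isotropic tensors, such as the cubic or the transversely isotropic tensors with given axes.

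\begin{theorem}\label{thm:main}
Let $\Omega$ be a bounded Lipschitz domain and $x_0\in\p\Omega$. There is a thin set $\sE$, depending only on $\Omega$ and $x_0$, with the following property. Suppose that $(\Omega,\cC,\rho)$ is non-scattering for $\ui$, and that for some $b\in\R^n$ and $c>0$
\begin{equation}\label{eq:nondeg}
b\cdot F\nu\ge c\quad\text{a.e.\ on $\p\Omega$ near $x_0$.}
\end{equation}
Then $x_0$ is regular in each of the following cases:
\begin{enumerate}
\item[(i)] $n=2$, or more generally some blow-up of $\Omega$ at $x_0$ is invariant under translations in $n-2$ independent directions;
\item[(ii)] $n=3$ and $\cC(x_0)$ is isotropic;
\item[(iii)] $n\ge 2$ and $\cC(x_0)\notin\sE$.
\end{enumerate}
For every $n$ and every $\cC$, the non-regular points near $x_0$ form a relatively closed set of Hausdorff dimension less than $n-1$.
\end{theorem}

Condition \eqref{eq:nondeg} is the non-degeneracy condition of \cite{KSS24}, imposed on just one component of the traction. It holds automatically if $\det F(x_0)\ne0$. Case (i) includes all edge points and all points where $\p\Omega$ is differentiable.

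\begin{corollary}\label{cor:higher}
Let $(\Omega,\cC,\rho)$ be non-scattering, and let $x_0$ be a regular point with $F(x_0)\nu(x_0)\ne0$, as in Theorem~\ref{thm:main}. If $\cC\in C^{k,\alpha}$ and $\rho\in C^{k-1,\alpha}$ near $x_0$ for some $k\ge1$, then $\p\Omega$ is $C^{k+1,\alpha}$ near $x_0$. If $\cC$ and $\rho$ are smooth, or analytic, then so is $\p\Omega$ near $x_0$.
\end{corollary}

In dimensions two and three, a condition at the single point $x_0$ rules out corners and cones. Example~\ref{ex:sharp} shows that it is sharp.

\begin{theorem}\label{thm:rank}
Let $\Omega$ be a bounded Lipschitz domain and $x_0\in\p\Omega$. Suppose that $n=2$, or that $n=3$ and $\cC$ is isotropic near $x_0$. If $(\Omega,\cC,\rho)$ is non-scattering for $\ui$ and $\rank F(x_0)\ge n-1$, then $\p\Omega$ is $C^1$ near $x_0$.
\end{theorem}

For instance, let both materials be isotropic, with Lam\'e moduli $\lambda,\mu$ inside and $\lambda_0,\mu_0$ outside. A Lipschitz inclusion in $\R^3$ that is not $C^1$ near $x_0$ scatters every plane shear wave if $\mu(x_0)\ne\mu_0$, and every plane pressure wave if $\lambda(x_0)\ne\lambda_0$.

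The Lipschitz assumption can be replaced by a density condition at one point.

\begin{theorem}\label{thm:rough}
Let $\Omega$ be bounded and measurable, and let $x_0\in\p\Omega$ satisfy $\liminf_{r\to0}r^{-n}|B_r(x_0)\setminus\Omega|>0$. There is a thin set $\sE$, depending only on $\Omega$ and $x_0$, such that $x_0$ is regular whenever $(\Omega,\cC,\rho)$ is non-scattering for $\ui$ and one of the following holds:
\begin{enumerate}
\item[(i)] $\cC(x_0)\notin\sE$ and $\det F(x_0)\ne0$;
\item[(ii)] near $x_0$ the tensor $\cC=\cC_0$ is isotropic and $\rho\in C^\alpha$, and $(\rho(x_0)-1)\ui(x_0)\ne0$.
\end{enumerate}
\end{theorem}

For a pure density contrast with $\ui(x_0)\ne0$, part (ii) answers the question on Lipschitz domains in \cite[Remark 1.3]{KSS26}, in every dimension. The next consequence has no condition on the wave and no exceptional set.

\begin{corollary}\label{cor:always}
Let $\Omega$ be a bounded Lipschitz domain and let $\cC,\rho$ be smooth. Suppose that a nonempty open subset $\Gamma$ of $\p\Omega$ contains no smooth embedded arc, and that $\cC-\cC_0$ is invertible on symmetric matrices at each point of $\Gamma$. Then the medium scatters every incident wave at every frequency.
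\end{corollary}

All these results rest on a theorem for general systems. Let $u$ take values in $\R^m$, and consider $H^1$ solutions of
\begin{equation}\label{eq:P}
\nabla\cdot(A\nabla u-F\chi_\Omega)=h\chi_\Omega,\qquad u=0\text{ a.e.\ outside }\Omega .
\end{equation}
Here $A,F\in C^\alpha$, $h\in L^\infty$, and $AM:M\ge c|M|^2$ for all $m\times n$ matrices $M$. No symmetry of $A$ is required.

\begin{theorem}\label{thm:flat}
Let $(u,\Omega)$ solve \eqref{eq:P} near $x_0\in\p\Omega$. Assume either that $F(x_0)$ is injective, or that $|\Omega\cap B_r(x)|\ge cr^n$ for all $x\in\supp\chi_\Omega$ near $x_0$ and all small $r$. If one blow-up of $\Omega$ at $x_0$ is a half-space $\{\nu\cdot x>0\}$ with $F(x_0)\nu\ne0$, then $x_0$ is regular.
\end{theorem}

Theorem~\ref{thm:flat} is proved in Section~\ref{sec:flat}. Although solutions are not assumed to minimize any functional over domains, they satisfy a Caccioppoli inequality relative to every half-space solution (Lemma~\ref{lem:cacc}). This makes possible an excess decay argument in the style of De Giorgi and Allard \cite{All72}. Linearization was used earlier in place of the maximum principle by Andersson \cite{And16}, for the Signorini problem. Lipschitz bounds for solutions of other vectorial Bernoulli problems are proved in \cite{DHN26}. In Section~\ref{sec:global} we classify blow-ups, without knowing that they are homogeneous, and deduce the elastic theorems. Corollary~\ref{cor:higher} is proved in Appendix~\ref{app}.

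\subsection{Further directions}
We first show that the rank condition in Theorem~\ref{thm:rank} cannot be lowered.

\begin{example}\label{ex:sharp}
Let the background be isotropic. In $\R^3$ take $\ui=\cos(kx_3)e_3$ with $\kappa^2=(\lambda_0+2\mu_0)k^2$, and $\Omega=D\times(0,\pi/k)$ for any bounded Lipschitz domain $D\subset\R^2$. Give the inclusion the constant parameters $\lambda=\lambda_0$, $\mu\ne\mu_0$ and $\rho=(\lambda_0+2\mu)/(\lambda_0+2\mu_0)$. Then
\[
F=2(\mu-\mu_0)k\sin(kx_3)\,e_3\otimes e_3 .
\]
Thus $F\nu=0$ on $\p\Omega$, and $\us=0$ solves \eqref{eq:elastic}. The rank of $F$ is one on the lateral boundary, which need not be $C^1$ anywhere.

In $\R^2$ take the classical Lam\'e mode $\ui=(\cos x_1\sin x_2,-\sin x_1\cos x_2)$ of the square $\Omega=(0,\pi)^2$, with $\kappa^2=2\mu_0$. Its strain vanishes on $\p\Omega$. As in the scalar example of \cite{CVX23}, the medium $\cC=2\cC_0$, $\rho=2$ is non-scattering, and $F=0$ at the corners.
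\end{example}

We do not know whether $\sE$ can be taken empty in Theorem~\ref{thm:main} when $n\ge3$. The complement of a blow-up is an unbounded inclusion in which one uniform eigenstress produces a uniform strain. The question is therefore an unbounded version of the strong Eshelby problem, for which see \cite{ACK10,YHW22}.

\section{Proof of Theorem~\ref{thm:flat}}\label{sec:flat}

In this section $(u,\Omega)$ solves \eqref{eq:P} in $B_1$, and $\Omega\subset B_1$. We fix $\Lambda\ge1$ and assume that
\[
AM:M\ge\Lambda^{-1}|M|^2,\qquad |A|+|F|\le\Lambda,\qquad
\omega:=[A]_{C^\alpha}+[F]_{C^\alpha}+\|h\|_{L^\infty}\le1 .
\]
We also assume one of the two conditions
\begin{gather}
|\Omega\cap B_r(x)|\ge\Lambda^{-1}r^n\quad\text{whenever $x\in\supp\chi_\Omega$ and $B_r(x)\subset B_1$},\label{eq:S1}\\
|F(x)\xi|\ge\Lambda^{-1}|\xi|\quad\text{for all $x\in B_1$ and $\xi\in\R^n$}.\label{eq:S2}
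\end{gather}
Constants depend only on $n,m,\alpha,\Lambda$ unless stated otherwise. The rescaling $u(x+r\,\cdot)/r$ of a ball $B_r(x)\subset B_1$ preserves these assumptions and replaces $\omega$ by at most $r^\alpha\omega$.

We use the standard interior estimates for systems with H\"older coefficients and bounded data in divergence form \cite{Acq92,GM12}. They give $\nabla u\in\BMO_{\rm loc}$, and $\|u\|_{W^{1,p}(B_{7/8})}\le C_p(1+\|u\|_{L^2(B_1)})$ for all $p<\infty$. In particular $u$ is continuous.

Write $A_0=A(0)$ and $F_0=F(0)$. For $\xi\ne0$, ellipticity gives a unique $a(\xi)\in\R^m$ with
\begin{equation}\label{eq:a}
\big(A_0(a(\xi)\otimes\xi)-F_0\big)\xi=0 .
\end{equation}
The map $a$ is smooth and homogeneous of degree $-1$. Consider a half-space $H=\{\ell>0\}$, where $\ell$ is affine and $\nu=\nabla\ell$ is a unit vector. We put
\[
a=a(\nu),\qquad u_H=a\ell,\qquad \sigma_0=A_0(a\otimes\nu)-F_0,\qquad \tau=\sigma_0^Ta .
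\]
Then $\sigma_0\nu=0$ and $\tau\cdot\nu=0$. The pair $(a\ell_+,H)$ solves \eqref{eq:P} with data $A_0$, $F_0$ and $h=0$. We call $H$ \emph{admissible} if $|\ell(0)|\le\frac12$ and $|F_0\nu|\ge\Lambda^{-1}$; in that case $|a|\ge c>0$. The \emph{excess} is defined by
\[
\Exc(H,r)^2=\frac1{r^{n+2}}\int_{\Omega\cap B_r}|u-u_H|^2+\frac1{r^{n+1}}\int_{(\Omega\triangle H)\cap B_r}|\ell| .
\]

The following inequality takes the place of the comparison principle.

\begin{lemma}\label{lem:cacc}
For every half-space $H$,
\[
\int_{\Omega\cap B_{3/4}}|\nabla u-\nabla u_H|^2\le C\big(\Exc(H,1)^2+\omega^2\big).
\]
\end{lemma}

\begin{proof}
Let $w=u-u_H$ and $R=(A-A_0)(a\otimes\nu)-(F-F_0)$, so that $|R|\le C\omega$. Since $\nabla u=0$ a.e.\ outside $\Omega$, the equation reads
\begin{equation}\label{eq:weak}
\int_\Omega(A\nabla w+\sigma_0+R):\nabla\varphi=-\int_\Omega h\cdot\varphi\qquad\text{for all }\varphi\in H^1_0(B_1).
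\end{equation}
Take $\varphi=\phi^2w$, where $\phi\in C_c^\infty(B_1)$ equals $1$ on $B_{3/4}$. Only the term containing $\sigma_0$ needs care. Since $\phi^2u$ vanishes outside $\Omega$,
\[
\int_\Omega\sigma_0:\nabla(\phi^2u)=\int_{B_1}\sigma_0:\nabla(\phi^2u)=0 .
\]
Since $\sigma_0\nu=0$, we have $\sigma_0:\nabla(\phi^2u_H)=\ell\,\tau\cdot\nabla\phi^2$. The integral of this function over $H$ is zero, because $\tau$ is tangent to $\p H$. Hence
\[
\Big|\int_\Omega\sigma_0:\nabla(\phi^2w)\Big|=\Big|\int(\chi_\Omega-\chi_H)\,\ell\,\tau\cdot\nabla\phi^2\Big|\le C\Exc(H,1)^2 .
\]
Ellipticity and Young's inequality handle the remaining terms.
\end{proof}

Next we show that $\Omega$ cannot have very sparse parts.

\begin{lemma}\label{lem:clear}
There is $\delta>0$ such that $\|u\|_{L^2(B_1)}+|\Omega|+\omega\le\delta$ implies $|\Omega\cap B_{1/2}|=0$.
\end{lemma}

\begin{proof}
This is clear under \eqref{eq:S1}, so assume \eqref{eq:S2}. Fix $x\in B_{1/2}$. For $r\le\frac12$ let $d(r)$ and $D(r)$ be the averages of $\chi_\Omega$ and $|\nabla u|^2$ over $B_r(x)$, and let $\Theta=d+D$.

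Test the equation with $\phi^2u$, where $\phi$ is a cutoff for $B_r(x)$. As above, the constant matrix $F(x)$ contributes nothing. Therefore
\begin{equation}\label{eq:cacc0}
D(r/2)\le Cr^{-n-2}\int_{B_r(x)}|u|^2+C\omega^2d(r).
\end{equation}
In particular $\Theta(1/4)\le C\delta$. If $d(r)\le\frac12$, the H\"older and Sobolev--Poincar\'e inequalities bound the first term on the right by $Cd(r)^\beta D(r)$, with $\beta=\beta(n)>0$.

The equation also gives
\[
F(x)\nabla\chi_\Omega=\nabla\cdot\big(A\nabla u-(F-F(x))\chi_\Omega\big)-h\chi_\Omega .
\]
Recall Ne\v cas' inequality $\|g-\bar g\|_{L^2(B)}\le C\|\nabla g\|_{H^{-1}(B)}$, where $\bar g$ is the mean of $g$ on the ball $B$ and $H^1_0(B)$ carries the gradient norm. Together with \eqref{eq:S2} it yields $d(1-d)\le C(D+\omega^2d)$. So for small $\delta$ we have $d(r)\le CD(r)$ whenever $d(r)\le\frac12$.

If $\Theta(r)\le2^{-n-1}$, then $d(r/2)\le\frac12$, and these estimates combine to give
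\[
\Theta(r/2)\le C\big(\Theta(r)^\beta+\omega^2\big)\Theta(r).
\]
For small $\delta$ it follows that $\Theta(2^{-k})\to0$. Thus $\Omega$ has density zero at every point of $B_{1/2}$.
\end{proof}

\begin{lemma}\label{lem:close}
For each $\eta\in(0,\frac12)$ there is $\eps>0$ with the following property. If $H$ is admissible and $\Exc(H,1)+\omega\le\eps$, then in $B_{3/4}$
\[
|u-a\ell_+|\le\eta,\qquad u\ne0\text{ on }\{\ell>\eta\},\qquad |\Omega\cap\{\ell<-\eta\}|=0 .
\]
In particular $\p\Omega\cap B_{3/4}\subset\{|\ell|\le\eta\}$.
\end{lemma}

\begin{proof}
The definition of the excess gives $\|u-a\ell_+\|_{L^2(B_1)}\le C\eps$ and $|\Omega\cap\{\ell<-\eta/2\}|\le2\eps^2/\eta$. Since $u$ is bounded in $C^{1/2}(B_{7/8})$, the difference $u-a\ell_+$ tends to zero uniformly on $B_{3/4}$ as $\eps\to0$. As $|a|\ge c$, the first two claims follow. For the third, apply Lemma~\ref{lem:clear} to the rescalings of the balls $B_{\eta/2}(x)$ with $x\in B_{3/4}$ and $\ell(x)<-\eta$.
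\end{proof}

We now turn to the linearized problem. Write $x=(x',x_n)$, $Q=\{|x'|<\frac12,\ |x_n|<\frac12\}$ and $Q^+=Q\cap\{x_n>0\}$.

\begin{lemma}\label{lem:linear}
Let $H=\{x_n>0\}$ be admissible. Let $W\in H^1(Q^+)$ have trace $-a\psi$ on $\{x_n=0\}$, where $\psi=\psi(x')$ is scalar, and suppose that
\begin{equation}\label{eq:linear}
\int_{Q^+}A_0\nabla W:\nabla\varphi=\int_{\{x_n=0\}}\psi\,\sigma_0:\nabla\varphi\qquad\text{for all }\varphi\in C_c^\infty(Q).
\end{equation}
Then $\|W\|_{C^2(Q^+\cap B_{1/4})}\le C\|W\|_{H^1(Q^+)}$. With $p=\nabla\psi(0)\perp e_n$, the first order Taylor polynomial of $W$ at $0$ is
\[
T(x)=-a\,(\psi(0)+p\cdot x)-\big(Da(e_n)p\big)x_n .
\]
\end{lemma}

\begin{proof}
Since $\sigma_0e_n=0$, the right side of \eqref{eq:linear} contains only tangential derivatives of $\varphi$. The hypotheses are preserved, on smaller cylinders, by mollifying in $x'$ and then differentiating in $x'$. After mollification $\psi$ is smooth, and we may take $\varphi=\phi^2W$ with a cutoff $\phi\ge0$. The right side becomes
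\[
-\int_{\{x_n=0\}}\psi\,\tau\cdot\nabla(\phi^2\psi)=-\frac12\int_{\{x_n=0\}}\psi^2\,\tau\cdot\nabla\phi^2 .
\]
Its absolute value is at most
\[
C_\phi\int_{\{x_n=0\}}\phi|W|^2\le C_\phi\int_{Q^+\cap\,\supp\phi}\big(\phi|W||\nabla W|+|W|^2\big).
\]
Hence $\int_{Q^+}\phi^2|\nabla W|^2\le C_\phi\int_{Q^+\cap\,\supp\phi}|W|^2$. By induction, all tangential derivatives of $W$ are bounded in $H^1$ on smaller half-cylinders. The other derivatives are then bounded by means of $\nabla\cdot(A_0\nabla W)=0$, in which the coefficient of $\p_n^2W$ is invertible. This proves the estimate.

Integration by parts in \eqref{eq:linear} gives $(A_0\nabla W)e_n=\sigma_0\nabla\psi$ on $\{x_n=0\}$. We have $\nabla W(0)=-a\otimes p+\p_nW(0)\otimes e_n$, so this boundary condition determines $\p_nW(0)$ from $p$. Differentiating \eqref{eq:a} at $e_n$ in the direction $p$ gives
\[
\big(A_0(Da(e_n)p\otimes e_n+a\otimes p)\big)e_n+\sigma_0p=0 .
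\]
Therefore $\p_nW(0)=-Da(e_n)p$.
\end{proof}

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,\frac18)$, $\eps_1\in(0,1)$ and $C_1$ with the following property. Suppose that $0\in\p\Omega$, that $H$ is admissible, and that
\[
\Exc(H,1)\le\eps,\qquad\omega\le\eps_1\eps,\qquad 0<\eps\le\eps_1 .
\]
Then there is a half-space $H'=\{\ell'>0\}$, with unit normal $\nu'=\nabla\ell'$, such that
\[
|\nu'-\nu|\le C_1\eps,\qquad|\ell'(0)|\le\theta/2,\qquad\Exc(H',\theta)\le\theta^\alpha\eps .
\]
\end{lemma}

\begin{proof}
The constants $\theta$ and $C_1$ are specified at the end in terms of $n,m,\alpha,\Lambda$. If no $\eps_1$ works, there are counterexamples $(u_j,\Omega_j,H_j,\eps_j)$ with $\eps_j\to0$ and $\omega_j/\eps_j\to0$. The conclusions of Lemma~\ref{lem:close} hold for them with some $\eta_j\to0$. Choose coordinates in which $\ell_j=x_n$ and the center $z_j$ of the ball lies on the $x_n$-axis. Then $|z_j|\le\eta_j$, since $z_j\in\p\Omega_j$. So $\overline Q\subset B_{3/4}(z_j)$ for large $j$.

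Passing to a subsequence, the frozen coefficients converge to some $A_0,F_0$. The associated quantities satisfy $a_j\to a\ne0$ and $\sigma_j\to\sigma_0$. Put $w_j=u_j-a_jx_n$ and $W_j=w_j/\eps_j$. By Lemma~\ref{lem:cacc},
\begin{equation}\label{eq:Wbound}
\int_{\Omega_j\cap Q}|W_j|^2+|\nabla W_j|^2\le C .
\end{equation}

\medskip\noindent\textbf{Step 1: Approximation by an epigraph.}
Let $f_j(x')$ be the largest $t\in[-\frac12,\frac12]$ with $u_j(x',t)=0$. This function is upper semicontinuous, and $|f_j|\le\eta_j$. The set $G_j=\{x\in Q:x_n>f_j(x')\}$ is contained in $\Omega_j$. Let $Z_j=(\Omega_j\cap Q)\setminus G_j$, with vertical slices $Z_j(x')$. For a.e.\ $x'$,
\[
0=\int_{-1/2}^{f_j(x')}\p_nu_j\,dx_n=\int_{Z_j(x')}\p_nw_j\,dx_n+a_j|Z_j(x')| .
\]
By the Cauchy--Schwarz inequality, $|a_j|^2|Z_j(x')|\le\int_{Z_j(x')}|\p_nw_j|^2\,dx_n$. Also $|x_n|+|w_j|\le C\eta_j$ on $Z_j$. Therefore
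\begin{equation}\label{eq:Z}
|Z_j|\le C\eps_j^2,\qquad\int_{Z_j}\big(|w_j|^2+|x_n|\big)=o(\eps_j^2).
\end{equation}

\medskip\noindent\textbf{Step 2: Compactness.}
By \eqref{eq:Wbound}, a subsequence of $W_j$ converges weakly in $H^1(Q\cap\{x_n>\delta\})$ for every $\delta>0$. The limit satisfies $\|W\|_{H^1(Q^+)}\le C$, and $\chi_{\Omega_j}\nabla W_j\rightharpoonup\chi_{Q^+}\nabla W$ in $L^2(Q)$.

Let $\psi_j=f_j/\eps_j$. Since $W_j(x',f_j(x'))=-a_j\psi_j(x')$, we have
\begin{equation}\label{eq:trace}
|W_j(x',t)+a_j\psi_j(x')|^2\le(\delta+\eta_j)\int_{f_j(x')}^{1/2}|\p_nW_j|^2\,dx_n\qquad\text{for }f_j(x')<t\le\delta .
\end{equation}
Take $t=\delta$ and integrate in $x'$. The traces $W_j(\cdot,\delta)$ converge strongly in $L^2$, so
\[
\limsup_{j\to\infty}\|a_j\psi_j+W(\cdot,\delta)\|_{L^2}\le C\delta^{1/2}.
\]
Letting $\delta\to0$, we find that $\psi_j\to\psi$ in $L^2$, where $W(\cdot,0)=-a\psi$. Now \eqref{eq:trace} also gives $\int_{G_j\cap\{x_n<\delta\}}|W_j|^2\le C(\delta+\eta_j)$. Hence $\chi_{G_j}W_j\to\chi_{Q^+}W$ strongly in $L^2(Q)$.

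\medskip\noindent\textbf{Step 3: The limit equation.}
Let $\varphi\in C_c^\infty(Q)$. Since $\sigma_je_n=0$, we have $\int_{Q^+}\sigma_j:\nabla\varphi=0$. By \eqref{eq:Z},
\[
\frac1{\eps_j}\int_{\Omega_j}\sigma_j:\nabla\varphi=-\frac1{\eps_j}\int\!\!\int_0^{f_j(x')}\sigma_j:\nabla\varphi\,dx_n\,dx'+O(\eps_j)\longrightarrow-\int_{\{x_n=0\}}\psi\,\sigma_0:\nabla\varphi .
\]
Dividing \eqref{eq:weak} by $\eps_j$ and passing to the limit, we obtain \eqref{eq:linear}.

\medskip\noindent\textbf{Step 4: Conclusion.}
Let $p$ and $T$ be as in Lemma~\ref{lem:linear}. Put $q(x')=\psi(0)+p\cdot x$ and $H_j'=\{x_n>\eps_jq(x')\}$. Since the map $\xi\mapsto a_j(\xi)$ is homogeneous of degree $-1$,
\[
u_{H_j'}=(x_n-\eps_jq)\,a_j(e_n-\eps_jp)=a_jx_n+\eps_jT+o(\eps_j)
\]
uniformly on $Q$. On each vertical line, the integral of $|\ell_j'|$ over $(G_j\triangle H_j')\cap Q$ is at most $\eps_j^2|\psi_j-q|^2$. By \eqref{eq:Z}, the set $Z_j$ contributes $o(\eps_j^2)$ to both terms of the squared excess. Since $B_\theta(z_j)\subset B_{2\theta}$ for large $j$, Step 2 and Lemma~\ref{lem:linear} give
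\[
\limsup_{j\to\infty}\frac{\Exc(H_j',\theta)^2}{\eps_j^2}\le\frac1{\theta^{n+2}}\int_{Q^+\cap B_{2\theta}}|W-T|^2+\frac1{\theta^{n+1}}\int_{|x'|<2\theta}|\psi-q|^2\le C\theta^2 .
\]
Moreover $|\nu_j'-e_n|\le C\eps_j$ and $\ell_j'(z_j)\to0$. The constant $C$ does not depend on $\theta$ or on the sequence. With $C_1=C$ and $C\theta^2<\theta^{2\alpha}$, we have a contradiction for large $j$.
\end{proof}

Iterating this lemma gives the main result of the section.

\begin{proposition}\label{prop:eps}
There is $\eps_0>0$ with the following property. Let $H=\{\nu\cdot x>0\}$ be admissible and let $\Exc(H,1)+\omega\le\eps\le\eps_0$. Then in $B_{1/4}$ the set $\Omega$ is the epigraph of a $C^{1,\alpha}$ function over $\p H$, and its inward normal differs from $\nu$ by at most $C\eps$.
\end{proposition}

\begin{proof}
We may assume $\eps>0$. We use the preceding lemmas with $2\Lambda$ in place of $\Lambda$. Let $x\in\p\Omega\cap B_{1/2}$. By Lemma~\ref{lem:close}, $|\nu\cdot x|\le\frac14$. Rescale $B_{1/2}(x)$ to $B_1$ and freeze the coefficients at $x$. The excess is then at most $C\eps$.

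Apply Lemma~\ref{lem:decay} successively at the radii $r_k=\theta^k/2$, with $C\eps_1^{-1}\eps\theta^{k\alpha}$ in the role of $\eps$. The changes of the normal add up to at most $C\eps$, so admissibility persists if $\eps_0$ is small. We obtain half-spaces $H_k(x)$ with normals $\nu_k(x)\to\nu(x)$. The excess of $H_k(x)$ in $B_{r_k}(x)$ is at most $C\eps r_k^\alpha$, and
\[
|\nu_k(x)-\nu(x)|\le C\eps r_k^\alpha,\qquad|\nu(x)-\nu|\le C\eps .
\]

Lemma~\ref{lem:close}, applied at each scale, gives $|\nu(x)\cdot(y-x)|\le\eta(|y-x|)\,|y-x|$ for $y\in\p\Omega\cap B_{1/4}(x)$. Here $\eta(r)\to0$ as $r\to0$, and $\sup\eta$ is small with $\eps_0$. Now $\chi_\Omega$ is locally constant off $\p\Omega$, and in $B_{3/4}$ it equals $\chi_H$ outside a narrow slab around $\p H$. So each line parallel to $\nu$ that meets $B_{1/3}$ contains exactly one point of $\p\Omega\cap B_{1/2}$. These points form a differentiable graph with normal $\nu(x)$.

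It remains to show that $\nu(x)$ is H\"older continuous. Given nearby points $x,y$ of the graph, choose $k$ with $\theta r_k<4|x-y|\le r_k$. The ball $B_{r_k/8}(x+r_k\nu/2)$ lies in $\Omega\cap B_{r_k}(x)\cap B_{r_k}(y)$. On this ball both affine maps $u_{H_k(x)}$ and $u_{H_k(y)}$ approximate $u$ in the quadratic mean to within $C\eps r_k^{1+\alpha}$. Their gradients therefore differ by at most $C\eps r_k^\alpha$. These gradients have the form $a\otimes\nu_k(x)$ and $\tilde a\otimes\nu_k(y)$ with $|a|\ge c$, and both normals are close to $\nu$. Hence $|\nu_k(x)-\nu_k(y)|\le C\eps r_k^\alpha$, and so $|\nu(x)-\nu(y)|\le C\eps|x-y|^\alpha$.
\end{proof}

Finally we need compactness of rescaled solutions. We allow the centers to move.

\begin{lemma}\label{lem:blowup}
Let $x_j\in\p\Omega$, $x_j\to0$ and $r_j\to0$. Put $u_j=u(x_j+r_j\,\cdot)/r_j$ and $\chi_j=\chi_\Omega(x_j+r_j\,\cdot)$, and suppose that $\chi_j$ converges weakly-$*$ to $\chi_0\not\equiv1$. Then a subsequence of $u_j$ converges locally uniformly to a map $u_0$ with
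\[
\nabla u_0\in\BMO(\R^n),\qquad\nabla\cdot(A_0\nabla u_0)=F_0\nabla\chi_0,\qquad(1-\chi_0)u_0=0,
\]
and $0\in\supp\chi_0$. Moreover:
\begin{enumerate}
\item[(a)] If $F_0$ is injective, then $\chi_j\to\chi_0$ in $L^1_{\rm loc}$, so $\chi_0$ is a characteristic function.
\item[(b)] If $\chi_0=\chi_H$ with $H=\{\nu\cdot x>0\}$, then $\Exc(H,1)\to0$ for the rescaled solutions.
\end{enumerate}
\end{lemma}

\begin{proof}
On each fixed ball and for large $j$, the $\BMO$ seminorm of $\nabla u_j$ is bounded by a constant independent of the ball. Since $\chi_0\not\equiv1$, both $u_j$ and $\nabla u_j$ vanish on a fixed proportion of some ball. By the John--Nirenberg and Poincar\'e inequalities, $u_j$ is bounded in $W^{1,p}_{\rm loc}$ for all $p<\infty$. This gives the convergence and the three displayed properties. If $\chi_0$ vanished near $0$, so would $u_0$, and Lemma~\ref{lem:clear} would contradict $x_j\in\p\Omega$.

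(a) Let $0\le\phi\in C_c^\infty(\R^n)$. We have $\chi_j\nabla(\phi u_j)=\nabla(\phi u_j)$ a.e., and the same holds for $\chi_0$ and $u_0$. Testing the equations with $\phi u_j$ and $\phi u_0$ therefore gives
\[
\int A_0\nabla u_j:\nabla(\phi u_j)\to0=\int A_0\nabla u_0:\nabla(\phi u_0).
\]
It follows that $\int\phi A_0\nabla u_j:\nabla u_j\to\int\phi A_0\nabla u_0:\nabla u_0$, so $\nabla u_j\to\nabla u_0$ strongly in $L^2_{\rm loc}$. The equations then show that $F_0\nabla(\chi_j-\chi_0)\to0$ in $H^{-1}$ on every ball. Injectivity and Ne\v cas' inequality give the claim.

(b) The map $u_0-a(\nu)(\nu\cdot x)_+$ solves the homogeneous system with constant coefficients, so it is analytic. It vanishes on a half-space, hence everywhere. Also $\chi_j\to\chi_H$ in $L^1_{\rm loc}$, because the weak limit is a characteristic function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
After translating $x_0$ to $0$ and rescaling, the assumptions of this section hold and $H=\{\nu\cdot x>0\}$ is admissible, provided that $\Lambda$ is large. By Lemma~\ref{lem:blowup}(b), Proposition~\ref{prop:eps} applies at one of the scales $r_j$.
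\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:rank} and \ref{thm:rough}}\label{sec:global}

We first study blow-ups. Let $A$ and $F$ be constant, and define the matrix $L(\xi)$ by $L(\xi)a=(A(a\otimes\xi))\xi$. Here we only require $L(\xi)a\cdot a>0$ for $a,\xi\ne0$, which is the Legendre--Hadamard condition. For a measurable set $\Omega\subset\R^n$ we write $E=\R^n\setminus\Omega$, and we always assume that $E$ is \emph{thick}:
\[
\liminf_{r\to\infty}r^{-n}|E\cap B_r|>0 .
\]
A \emph{global solution} on $\Omega$ is a map $u$ with
\[
\nabla u\in\BMO(\R^n),\qquad\nabla\cdot(A\nabla u)=F\nabla\chi_\Omega\text{ in }\R^n,\qquad u=0\text{ a.e.\ on }E .
\]
Let $\cF(A,\Omega)$ be the linear space of matrices $F$ for which a global solution exists. Note that $\Omega$ is a Lipschitz epigraph in a direction $d$ exactly when $\chi_\Omega$ is nonconstant and $\p_{d'}\chi_\Omega\ge0$ for all $d'$ near $d$.

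Global solutions are potentials. Let $K$ be the kernel, homogeneous of degree $1-n$, whose Fourier transform is $-iL(\xi)^{-1}F\xi$. For $g\in L^\infty(\R^n)$ put
\[
P_{A,F}\,g(x)=\int\Big[K(x-y)-\chi_{\{|y|>1\}}\big(K(-y)+\nabla K(-y)x\big)\Big]g(y)\,dy .
\]
For fixed $x$ the bracket is integrable in $y$. The map $u=P_{A,F}\,g$ is continuous and solves $\nabla\cdot(A\nabla u)=F\nabla g$, and its gradient lies in $\BMO$ by Calder\'on--Zygmund theory. By Liouville's theorem, any other solution with gradient in $\BMO$ differs from it by an affine map. Thus
\begin{equation}\label{eq:affine}
F\in\cF(A,\Omega)\iff P_{A,F}\chi_\Omega\text{ agrees with an affine map on }\supp\chi_E .
\end{equation}
For fixed $x$, $g$ and $F$, the value $P_{A,F}\,g(x)$ is real analytic in $A$. Indeed, the symbol is an analytic function of $A$ with values in $C^k(S^{n-1})$ for every $k$. For large $k$ the linear map taking the symbol to $K\in C^2(S^{n-1})$ is bounded.

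We start with the Laplacian. Let $N$ solve $\Delta N=\chi_\Omega$ with $D^2N\in\BMO$; it is unique up to a harmonic polynomial of degree two. Define the linear spaces
\[
\cV(\Omega)=\{e\in\R^n:\p_eN\text{ is affine on }E\},\qquad\cI(\Omega)=\{e\in\R^n:\p_e\chi_\Omega=0\}.
\]
Thus $e\in\cV(\Omega)$ if and only if there is a function $v_e$ with
\[
\nabla v_e\in\BMO,\qquad\Delta v_e=\p_e\chi_\Omega,\qquad v_e=0\text{ a.e.\ on }E .
\]
This function is unique, and $\cI(\Omega)$ is the kernel of the linear map $e\mapsto v_e$ on $\cV(\Omega)$.

The next lemma uses the Alt--Caffarelli--Friedman formula in the manner of \cite{CKS00,ACS01}. We need the following inequality, which is derived in the proof of \cite[Lemma 5.1]{ACF84} from \cite{FH76}. Let $v\ge0$ be continuous and subharmonic in $\R^n$, and let $s(r)$ be the proportion of $\p B_r$ on which $v>0$. Then $I(r)=\int_{B_r}|\nabla v|^2|x|^{2-n}\,dx$ satisfies
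\begin{equation}\label{eq:ACF}
rI'(r)\ge4(1-s(r))I(r)\quad\text{for a.e.\ }r .
\end{equation}

\begin{lemma}\label{lem:sign}
None of the functions $v_e$ changes sign. If $\cV(\Omega)=\R^n$, then $\Omega$ is a null set or a half-space.
\end{lemma}

\begin{proof}
The function $v=v_e$ is harmonic in the open set $\{v\ne0\}$, since $\chi_\Omega=1$ there. So its positive and negative parts are subharmonic. Let $I_\pm$ be their integrals as above, and let $\vartheta(r)$ be the proportion of $\p B_r$ that lies in $E$. By \eqref{eq:ACF},
\[
r(I_+I_-)'\ge(4+4\vartheta)I_+I_- .
\]
Since $E$ is thick, $\int_1^R\vartheta(r)\,dr/r\ge c\log R-C$. If $v$ changed sign, we would get $I_+I_-(R)\ge c'R^{4+4c}$ for large $R$. But $\nabla v\in\BMO$ gives $I_\pm(R)\le CR^2\log^2R$. So $v$ has one sign.

A linear space of functions that do not change sign has dimension at most one. Indeed, the unit circle of a two-dimensional subspace would be the disjoint union of the nonempty closed sets $\{v\ge0\}$ and $\{v\le0\}$.

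Now let $\cV(\Omega)=\R^n$. Then $\dim\cI(\Omega)\ge n-1$, so we may assume that $\chi_\Omega$ and $N$ depend only on $x_n$. The gradient of $v=v_{e_n}$ differs from $\chi_\Omega e_n$ by a constant, which is zero because both vanish on $E$. So $v$ is a nondecreasing function of $x_n$, and $E=\{v=0\}$. As $v$ has one sign, $E$ is a half-space or all of $\R^n$.
\end{proof}

If $e\in\cV(\Omega)$ and $v_e\ge0$, then $v_e$ is subharmonic, so $\p_e\chi_\Omega\ge0$. We can then slide $\Omega$ to infinity and gain a symmetry. Part (b) of the next lemma, which uses a Baiocchi transform \cite{Bai72}, lets us return to $\Omega$.

\begin{lemma}\label{lem:slide}
Let $e\in\cV(\Omega)$ and $v_e\ge0$. Let $\chi_{\Omega_1}$ be the decreasing limit of $\chi_\Omega(\cdot-te)$ as $t\to+\infty$. Then $\Omega_1\subset\Omega$ and $\cI(\Omega_1)\supset\cI(\Omega)+\R e$. Moreover:
\begin{enumerate}
\item[(a)] $\cF(A,\Omega)\subset\cF(A,\Omega_1)$ for every $A$.
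\item[(b)] If $\cV(\Omega_1)=\R^n$, then $\cV(\Omega)=\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions are clear. Put $\chi^t=\chi_\Omega(\cdot-te)$. The sets $E+te$ increase to $E_1=\R^n\setminus\Omega_1$. By dominated convergence, $P_{A,F}\chi^t\to P_{A,F}\chi_{\Omega_1}$ pointwise. We shall use that a pointwise limit of affine maps on a set of positive measure is affine there.

(a) Let $F\in\cF(A,\Omega)$. For $t\ge s\ge0$, the map $P_{A,F}\chi^t$ is affine on $E+te\supset E+se$. So $P_{A,F}\chi_{\Omega_1}$ is affine on each $E+se$. These sets all contain $E$, so the affine map does not depend on $s$.

(b) Up to an affine function of $x$, the difference $N(x)-N(x-te)$ equals
\[
\int_0^tv_e(x-se)\,ds .
\]
This integral vanishes a.e.\ on $E$, because $E-se\subset E$. So its gradient vanishes a.e.\ on $E$, and $\nabla N-\nabla N(\cdot-te)$ is affine on $E$. Up to an affine map, this difference is the potential $P_{\Id,\Id}(\chi_\Omega-\chi^t)$. Letting $t\to\infty$, we see that $\nabla N-\nabla N_1$ is affine on $E$, where $N_1$ is the function $N$ for $\Omega_1$. By assumption $\nabla N_1$ is affine on $E_1\supset E$. Hence $\nabla N$ is affine on $E$.
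\end{proof}

We now prove three Liouville theorems. The first continues analytically from a tensor for which the system decouples.

\begin{proposition}\label{prop:generic}
Suppose that $\Omega$ is neither a null set nor a half-space. There is a thin set $\sE$ such that, for every elasticity tensor $\cC\notin\sE$ and every $F\in\cF(\cC,\Omega)$:
\begin{enumerate}
\item[(a)] $F$ is not invertible;
\item[(b)] $\Omega$ is not a Lipschitz epigraph in any direction in the range of $F^T$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:sign}, $\cV(\Omega)\ne\R^n$. If $\cV(\Omega)\ne\cI(\Omega)$, choose $e\in\cV(\Omega)\setminus\cI(\Omega)$ with $v_e\ge0$ and replace $\Omega$ by $\Omega_1$. This raises $\dim\cI$. By Lemma~\ref{lem:slide}, after at most $n$ steps we reach a set $\Omega_*$ with
\[
\cV(\Omega_*)=\cI(\Omega_*)\ne\R^n,\qquad\cF(A,\Omega)\subset\cF(A,\Omega_*)\text{ for all }A .
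\]
In particular $\chi_*=\chi_{\Omega_*}$ is not constant.

Let $\cT$ be the space of $n\times n$ matrices $F$ with $F\nabla\chi_*=0$. It is contained in every $\cF(A,\Omega_*)$, with global solution $0$. Let $\mathscr U$ be the convex open set of tensors that have the elastic symmetries and satisfy the Legendre--Hadamard condition. It contains all elasticity tensors. It also contains the isotropic tensor $\cC_*$ with $\mu=1$ and $\lambda=-1$, for which $\nabla\cdot(\cC_*\nabla u)=\Delta u$. Thus $\cF(\cC_*,\Omega_*)$ consists of the matrices whose rows lie in $\cV(\Omega_*)=\cI(\Omega_*)$. That is,
\begin{equation}\label{eq:decoupled}
\cF(\cC_*,\Omega_*)=\cT .
\end{equation}

Let $F_1,\dots,F_k$ be a basis of a complement of $\cT$. Consider the functionals on maps $\R^n\to\R^n$ that are finite linear combinations of values of components at points of $\supp(1-\chi_*)$, and that annihilate all affine maps. A map is affine on this support if and only if all these functionals annihilate it. By \eqref{eq:affine} and \eqref{eq:decoupled}, we can choose $k$ of them, $\gamma_1,\dots,\gamma_k$, such that
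\[
\Psi(\cC)=\det\big(\gamma_i(P_{\cC,F_j}\chi_*)\big)_{i,j=1}^k
\]
is nonzero at $\cC_*$. The function $\Psi$ is real analytic on $\mathscr U$. The isotropic members of $\mathscr U$ form a convex set that contains $\cC_*$, and the isotropic elasticity tensors form an open subset of it. So $\Psi$ does not vanish identically on the latter. Hence the set $\sE$ of elasticity tensors with $\Psi=0$ is thin.

If $\cC\notin\sE$, then $\cF(\cC,\Omega_*)=\cT$. So every $F\in\cF(\cC,\Omega)$ satisfies $F\nabla\chi_*=0$. Since $\chi_*$ is not constant, (a) follows. For (b), suppose that $\Omega$ is a Lipschitz epigraph in the direction $d=F^Tb$. The inequalities $\p_{d'}\chi_\Omega\ge0$, for $d'$ near $d$, pass to limits of translates and hence to $\chi_*$. Together with $\p_d\chi_*=b\cdot F\nabla\chi_*=0$ they force $\nabla\chi_*=0$, a contradiction.
\end{proof}

In the plane we use Stroh's reduction \cite{Str58} to a first order system.

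\begin{proposition}\label{prop:plane}
Let $\Omega$ be a Lipschitz epigraph with $\dim\cI(\Omega)\ge n-2$. If $\Omega$ carries a global solution $u\not\equiv0$, then $\Omega$ is a half-space.
\end{proposition}

\begin{proof}
For $e\in\cI(\Omega)$, the derivative $\p_eu$ solves the homogeneous system and vanishes on an open set, so it is zero. The cross-section of $\Omega$ is again a Lipschitz epigraph. We may therefore assume that $n=2$.

The field $\sigma=A\nabla u-F\chi_\Omega$ is divergence free and vanishes on $E$, whose interior is connected. So there is a map $\Phi$ with $\p_1\Phi=\sigma e_2$, $\p_2\Phi=-\sigma e_1$ and $\Phi=0$ on $E$. Since $L(e_2)$ is invertible, these two relations can be solved for the $x_2$-derivative of $U=(u,\Phi)$:
\[
\p_2U=S\,\p_1U+c\,\chi_\Omega ,
\]
with a constant matrix $S$ and a constant vector $c$. The matrix $S$ has no real eigenvalue. Indeed, an eigenvector $(a,b)$ with real eigenvalue $p$ gives the solution $(x_1+px_2)^2(a,b)$ of the homogeneous system. This forces $L(e_1+pe_2)a=0$, so $a=0$, and then $b=0$.

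Choose a complex basis in which $S$ is lower triangular. Let $z$ be the first component of $U$ that is not identically zero. Then $\p_2z-p\,\p_1z=c'\chi_\Omega$ with $p\notin\R$. We have $c'\ne0$, since otherwise $z$ would be analytic and zero on $E$. After dividing by $c'$ and making a real linear change of variables, the equation becomes $(\p_1+i\p_2)z=\chi_\Omega$. Hence
\[
\Delta z=\p_1\chi_\Omega-i\,\p_2\chi_\Omega,\qquad\nabla z\in\BMO,\qquad z=0\text{ on }E .
\]
The real and imaginary parts show that $\cV(\Omega)=\R^2$ in the new variables. Lemma~\ref{lem:sign} finishes the proof.
\end{proof}

The first two cases of the next proof follow the reduction to the Newtonian potential used for bounded inclusions in \cite{ACK10,YHW22}. The case of a double eigenvalue is not settled in those papers. In our setting Lemma~\ref{lem:slide} resolves it.

\begin{proposition}\label{prop:iso}
Let $\Omega\subset\R^3$ be a Lipschitz epigraph, let $\cC$ be an isotropic elasticity tensor, and let $F\in\cF(\cC,\Omega)$ be symmetric. Suppose that $\rank F\ge2$, or that $\Omega$ is a Lipschitz epigraph in a direction in the range of $F$. Then $\Omega$ is a half-space.
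\end{proposition}

\begin{proof}
By Lemma~\ref{lem:sign} it suffices to show that $\cV(\Omega)=\R^3$. Rotate so that $F=\operatorname{diag}(s_1,s_2,s_3)$. The global solution satisfies
\[
\mu\Delta u+(\lambda+\mu)\nabla(\nabla\cdot u)=F\nabla\chi_\Omega .
\]
Taking the divergence and the curl, we see that the functions
\[
(\lambda+2\mu)\nabla\cdot u-\sum_is_i\p_i^2N\qquad\text{and}\qquad\mu(\p_ju_i-\p_iu_j)-(s_i-s_j)\p_i\p_jN
\]
are harmonic in $\R^3$. They lie in $\BMO$, so they are constant. Therefore, in the connected interior of $E$,
\begin{equation}\label{eq:const}
\Delta N=0,\qquad\sum_is_i\p_i^2N\ \text{ and }\ (s_i-s_j)\p_i\p_jN\ \text{ are constant.}
\end{equation}

\emph{Case 1: $s_1=s_2=s_3=s$.} Then $s\ne0$, and $u$ differs from $s(\lambda+2\mu)^{-1}\nabla N$ by an affine map. So $\cV(\Omega)=\R^3$. This argument uses no regularity of $\Omega$.

\emph{Case 2: the $s_i$ are distinct.} By \eqref{eq:const}, the mixed second derivatives of $N$ are constant on $E$. Also $\p_i^3N=-\sum_{j\ne i}\p_i\p_j^2N=0$ there. So $N$ is quadratic on $E$.

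\emph{Case 3: $s_1=s_2=s\ne s_3$.} By \eqref{eq:const}, $\nabla\p_3N$ is constant on $E$, so $e_3\in\cV(\Omega)$. Apply Lemma~\ref{lem:slide} with $e=\pm e_3$, the sign being chosen so that $v_e\ge0$. Then $F\in\cF(\cC,\Omega_1)$ and $\p_3\chi_{\Omega_1}=0$. It follows that $F\nabla\chi_{\Omega_1}=s\nabla\chi_{\Omega_1}$, so $s\,\Id\in\cF(\cC,\Omega_1)$.

If $s\ne0$, Case 1 gives $\cV(\Omega_1)=\R^3$. If $s=0$, then $F$ has rank one, so $\Omega$ is an epigraph in the direction $e$. Then $\Omega_1$ is a null set, and again $\cV(\Omega_1)=\R^3$. In both situations Lemma~\ref{lem:slide}(b) gives $\cV(\Omega)=\R^3$.
\end{proof}

We return to the scattering problem, with $F$ and $h$ given by \eqref{eq:F}. To put \eqref{eq:elastic} in the form \eqref{eq:P}, set
\[
AM=\cC M+\delta\big((\tr M)\Id-M^T\big).
\]
The added term is divergence free when $M=\nabla u$, so the equation does not change. Its quadratic form is $\delta\big((\tr M)^2-|M_{\rm sym}|^2+|M_{\rm skew}|^2\big)$. Hence $A$ is positive on all matrices if the constant $\delta>0$ is small. Iterating the interior $W^{1,p}$ estimate shows that $\us$, and hence $h$, is locally bounded. Section~\ref{sec:flat} therefore applies. Lipschitz domains satisfy \eqref{eq:S1} on small balls.

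We also fix the set $\sE$ for Theorems~\ref{thm:main} and~\ref{thm:rough}. Choose $r_j\to0$ such that $\chi_\Omega(x_0+r_j\,\cdot)$ converges weakly-$*$ to some $\chi_0$. The density assumption, which holds for Lipschitz domains, gives
\begin{equation}\label{eq:thick}
\int_{B_R}(1-\chi_0)\ge cR^n\quad\text{for all }R>0 .
\end{equation}
If $\chi_0$ is the characteristic function of a set $\Omega_0$ that is neither null nor a half-space, let $\sE$ be the set given by Proposition~\ref{prop:generic} for $\Omega_0$. Otherwise let $\sE=\emptyset$. This choice involves only $\Omega$ and $x_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=F(x_0)b$. By \eqref{eq:nondeg} and continuity, $d'\cdot\nu\ge0$ a.e.\ on $\p\Omega$ near $x_0$, for all $d'$ near $d$. Rescalings of a Lipschitz graph are precompact under locally uniform convergence. So every sequence of radii tending to zero has a subsequence that produces a blow-up $\Omega_0$. This set is a Lipschitz epigraph in the direction $d$, with $0\in\p\Omega_0$. By Lemma~\ref{lem:blowup}, $F(x_0)\in\cF(\cC(x_0),\Omega_0)$. The global solution is not zero, because $b\cdot F(x_0)\nabla\chi_{\Omega_0}=\p_d\chi_{\Omega_0}\ne0$.

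In case (i), apply Proposition~\ref{prop:plane} to the given blow-up. In case (ii), apply Proposition~\ref{prop:iso} to any blow-up. In case (iii), apply Proposition~\ref{prop:generic}(b) to the blow-up that defines $\sE$. In each case $\Omega_0$ must be a half-space. Its normal satisfies $b\cdot F(x_0)\nu=d\cdot\nu>0$, so $x_0$ is regular by Theorem~\ref{thm:flat}.

For the last assertion, let $\Sigma$ be the set of non-regular points in a small closed ball around $x_0$. It is closed by definition. We claim that there is $\delta>0$ such that, for $x\in\Sigma$ and $r<\delta$, the ball $B_r(x)$ contains a ball of radius $\delta r$ that is centered on $\p\Omega$ and misses $\Sigma$.

Otherwise there are $x_j\to x_*$ in $\Sigma$ and $r_j\to0$ that violate the claim with $\delta=1/j$. By Lemma~\ref{lem:blowup}, the rescaled solutions converge along a subsequence to a global solution on a set $\Omega_0$. As above, $\Omega_0$ is a Lipschitz epigraph in the direction $F(x_*)b$. By Rademacher's theorem, $\p\Omega_0$ has a tangent plane at some $y\in B_{1/2}$, and its normal $\nu$ there satisfies $F(x_*)\nu\ne0$. By Lemma~\ref{lem:blowup}(b), the excess of the global solution in $B_s(y)$ is less than $\eps_0/2$ for some $s<\frac12$. Proposition~\ref{prop:eps} then applies in $B_s(y)$ to the $j$th rescaled solution, for all large $j$. So $B_{sr_j/4}(x_j+r_jy)$ misses $\Sigma$. The distance from its center to $\p\Omega$ is $o(r_j)$, and this is a contradiction.

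By the claim, the projection of $\Sigma$ to the base $\R^{n-1}$ of the Lipschitz graph is uniformly porous. Such a set has Hausdorff dimension less than $n-1$, and hence so does $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We work in a neighborhood of $x_0$ in which $\Omega=\{x_n>f(x')\}$ and the hypotheses hold at every point. Let $x_j\to x$ be boundary points in this neighborhood, and let $r_j\to0$. Every limit $\Omega_0$ of $(\Omega-x_j)/r_j$ carries a global solution $u_0$, by Lemma~\ref{lem:blowup}.

This limit is a half-space. For $n=3$ use Proposition~\ref{prop:iso}. For $n=2$ use Proposition~\ref{prop:plane} if $u_0\not\equiv0$. If $u_0\equiv0$, then $F(x)\nabla\chi_{\Omega_0}=0$, so the planar epigraph $\Omega_0$ is invariant in one direction and is again a half-plane.

Call a slope $p\in\R^{n-1}$ \emph{degenerate at $x$} if $(-p,1)\in\ker F(x)$. There is at most one such slope. Suppose that the slope $p$ of $\p\Omega_0$ is not degenerate at $x$. Then Lemma~\ref{lem:blowup}(b) and Proposition~\ref{prop:eps} show that, along the subsequence,
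\begin{equation}\label{eq:slope}
x_j\text{ is regular for large }j,\quad\text{and}\quad\nabla f(x_j')\to p .
\end{equation}
Taking $x_j=x$, we see that either $x$ is regular or all blow-ups at $x$ have the degenerate slope. So $f$ is differentiable everywhere.

It remains to prove that $\nabla f$ is continuous at a non-regular point $x$. The slope $p_0=\nabla f(x')$ is the degenerate one. Suppose that $x_j\to x$ and $\nabla f(x_j')\to p_1\ne p_0$. Let $p_j(r)$ be the average of $\nabla f$ over the ball of radius $r$ around $x_j'$. This is a continuous function of $r$. By differentiability and the divergence theorem, $p_j(r)\to\nabla f(x_j')$ as $r\to0$, and $p_j(|x_j-x|)\to p_0$ as $j\to\infty$. So for large $j$ there is $r_j\in(0,|x_j-x|)$ with
\[
|p_j(r_j)-p_0|=\tfrac12|p_1-p_0| .
\]
Along a subsequence, $(\Omega-x_j)/r_j$ converges to a half-space with slope $p=\lim p_j(r_j)$. Since $p\ne p_0$, \eqref{eq:slope} gives $p=p_1$. This contradicts the choice of $r_j$.
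\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
(i) By Lemma~\ref{lem:blowup} and \eqref{eq:thick}, we have $\chi_0=\chi_{\Omega_0}$, where $\Omega_0$ has thick complement and $0\in\p\Omega_0$. Also $F(x_0)\in\cF(\cC(x_0),\Omega_0)$. By Proposition~\ref{prop:generic}(a) and the choice of $\sE$, the set $\Omega_0$ is a half-space. Theorem~\ref{thm:flat} now applies.

(ii) Near $x_0$ the field $u=\us$ solves $\nabla\cdot(\cC_0\nabla u)=h\chi_\Omega$. So $u\in W^{2,p}$ for all $p<\infty$, $u(x_0)=0$, and $h\in C^\alpha$ with $g:=h(x_0)\ne0$. The derivatives $\p_ku$ vanish a.e.\ outside $\Omega$ and satisfy
\[
\nabla\cdot\big(\cC_0\nabla\p_ku-(h\otimes e_k)\chi_\Omega\big)=0,\qquad k=1,\dots,n .
\]
Together these form a system \eqref{eq:P} with $n^2$ components. Its matrix $F(x_0)$ is the injective map $\xi\mapsto g\otimes\xi$. As in (i), we obtain a global solution on a blow-up $\Omega_0$ with thick complement and $0\in\p\Omega_0$. The identities
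\[
(\lambda_0+2\mu_0)\Delta(\nabla\cdot u)=\nabla\cdot(h\chi_\Omega),\qquad
\mu_0\Delta(\p_ku_i-\p_iu_k)=\p_k(h_i\chi_\Omega)-\p_i(h_k\chi_\Omega)
\]
concern linear combinations of the $n^2$ components, and they pass to the blow-up. They show that $g$ and all the vectors $g_ie_k-g_ke_i$ lie in $\cV(\Omega_0)$. These vectors span $\R^n$. By Lemma~\ref{lem:sign}, $\Omega_0$ is a half-space, and Theorem~\ref{thm:flat} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:always}]
Suppose that some incident wave is not scattered. If $F\nu\ne0$ at a point where $\Gamma$ is differentiable, then $\Gamma$ is smooth near that point, by Theorem~\ref{thm:flat} and Corollary~\ref{cor:higher}. Hence $F\nu=0$ a.e.\ on $\Gamma$.

Each row $X$ of $F$ is therefore a smooth vector field with $X\cdot\nabla\chi_\Omega=0$ near $\Gamma$. Its local flow preserves $\Omega$, and hence $\Gamma$. Since $\Gamma$ contains no smooth arc, $X=0$ on $\Gamma$. Thus $F=0$ on $\Gamma$, and the strain of $\ui$ vanishes there.

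This strain is analytic. It is not identically zero, because $\kappa>0$. So some derivative $g$ of one of its components, possibly of order zero, vanishes on $\Gamma$ while $\nabla g\ne0$ at some point of $\Gamma$. Near that point $\Gamma$ lies in the smooth hypersurface $\{g=0\}$, and it is open in this hypersurface by invariance of domain. This is a contradiction.
\end{proof}

\appendix
\section{Proof of higher regularity}\label{app}

We use the partial hodograph transform of \cite{KNS78}. The point to be checked is that the transformed boundary value problem is elliptic.

\begin{proof}[Proof of Corollary~\ref{cor:higher}]
Write \eqref{eq:elastic} in the form \eqref{eq:P}, with $u=\us$, $x_0=0$ and $\nu(0)=e_n$. Let $a\ne0$, $\sigma_0$ and $\tau$ be as in Section~\ref{sec:flat} for $H=\{x_n>0\}$. By Schauder theory for the Dirichlet problem, $u$ is $C^{1,\alpha}$ in $\overline\Omega$ near $0$. The conditions $u=0$ and $(A\nabla u-F)\nu=0$ on $\p\Omega$ give $\nabla u(0)=a\otimes e_n$.

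\medskip\noindent\textbf{Step 1: The transform.}
The map $y=(x',a\cdot u/|a|^2)$ is a $C^{1,\alpha}$ change of variables near $0$ that takes $\Omega$ to $\{y_n>0\}$. Put
\[
V(y)=u(x)-ax_n,\qquad\zeta=-a\cdot V/|a|^2,\qquad J=\Id+e_n\otimes\nabla\zeta .
\]
Then $x=y+\zeta e_n$, and $\p\Omega$ is the graph of $\zeta(\cdot,0)$. Both $V$ and $\nabla V$ vanish at $0$.

Let $\Pi$ be the orthogonal projection onto $a^\perp$. Then $\Pi V=0$ on $\{y_n=0\}$. If a test function $\varphi$ satisfies $\Pi\varphi=0$ on the boundary, then $\int_\Omega\Pi\sigma_0:\nabla\varphi=0$. For such $\varphi$ the equation therefore becomes
\[
\int_{\{y_n>0\}}\big(\mathcal A(y,V,\nabla V):\nabla\varphi+h\cdot\varphi\det J\big)\,dy=0,
\]
where
\[
\mathcal A=\big[A(x)(a\otimes e_n+\nabla V\,J^{-1})-F(x)-\Pi\sigma_0\big]\cof J .
\]
By \eqref{eq:F}, $h$ is a function of $(y,V)$ with the regularity of $\rho$.

\medskip\noindent\textbf{Step 2: Ellipticity.}
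At $(y,V,\nabla V)=0$ the bracket equals $(\Id-\Pi)\sigma_0=a\otimes\tau/|a|^2$. Also $\cof J=(1+\p_n\zeta)\Id-\nabla\zeta\otimes e_n$. So the derivative of $\mathcal A$ with respect to $\nabla V$ at this point, in the direction $M$, is
\[
A_0M+\frac a{|a|^2}\otimes\big(z_n\tau-(\tau\cdot z)e_n\big),\qquad z=-M^Ta/|a|^2 .
\]
The inner product of the second term with $M$ is $-z\cdot(z_n\tau-(\tau\cdot z)e_n)=0$. The linearized system is thus positive definite on all matrices near $0$. It carries the Dirichlet condition for $\Pi V$ and the natural condition $a\cdot\mathcal Ae_n=0$ for the remaining component. This problem is coercive, so it satisfies the complementing condition.

\medskip\noindent\textbf{Step 3: Conclusion.}
The tangential difference quotients of $V$ are bounded. They solve linear problems of the same type in divergence form, whose coefficients and data are bounded in $C^\alpha$. The energy and Schauder estimates bound them in $C^{1,\alpha}$ up to the boundary. The system then gives $\p_n^2V\in C^\alpha$, so $V\in C^{2,\alpha}$.

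A $C^{2,\alpha}$ solution of a nonlinear elliptic system with complementing boundary conditions has the full Schauder regularity of its data, and it is analytic if the data are; see \cite{ADN64} and \cite[Sections 6.7--6.8]{Mor66}. Hence $V$ is $C^{k+1,\alpha}$, smooth or analytic up to $\{y_n=0\}$, according to the hypotheses. The same holds for the graph of $\zeta(\cdot,0)$.
\end{proof}

\end{document}
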